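\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newtheorem{defi}{Definition}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}

\title[A filtered and equivariant K\"unneth formula]
{A filtered and equivariant K\"unneth formula in Floer homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a chain level K\"unneth formula for the Floer homology of Liouville domains which preserves the action filtration and the circle action. Besides the Cartesian product, it covers every compact set defined in terms of the radial coordinates of the factors. It yields an exact formula for Viterbo's capacity of monotone products. It also decides the conjecture of Haim-Kislev and Ostrover for the Gutt--Hutchings capacities of $p$-products: the conjecture holds for $p=2$ and fails for every other $p$, even for convex domains close to balls.
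\end{abstract}

\maketitle

\section{Introduction}

This article studies the Floer homology groups $FH_*(M)$, as defined by Viterbo \cite{Vi}, of a Liouville domain $M$, that is, of a compact symplectic manifold with restricted contact type boundary. They carry a filtration by the action and a circle action given by rotation of loops, and they receive a map $c_*$ from $H_*(M,\partial M)$. Oancea \cite{Oa} proved that $FH_*(M\times N)$ is given by the K\"unneth formula. His proof controls the filtration up to a factor $2$ and does not deal with the circle action. We recover both structures exactly. The answer then depends on the shape of the product, and we determine it for all shapes.

Let $M_1,\dots,M_m$ be Liouville domains with completions $\widehat M_i$. Let $r_i:\widehat M_i\to\RR_+=[0,\infty)$ be the radial coordinate, equal to $1$ on $\partial M_i$ and extended by $0$ on the skeleton. For a compact set $\Omega\subset\RR_+^m$ put
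$$V=\widehat M_1\times\dots\times\widehat M_m,\qquad r=(r_1,\dots,r_m),\qquad M_\Omega=r^{-1}(\Omega).$$
The unit cube gives the Cartesian product. For $m=2$, the set $\{w_1^{p/2}+w_2^{p/2}\le1\}$ gives the \emph{$p$-product} $M_1\times_pM_2$. If the factors are discs we get all toric domains.

The manifold $V$ is itself the completion of a Liouville domain. For a compact set $K\subset V$, let $FH^{[a,b)}_*(K)$ be the direct limit of the truncated Floer homologies of Hamiltonians which are linear at infinity and negative on $K$. For a Liouville domain $K$ with completion $V$ this is Viterbo's group. It is the homology of a complex $FC^{[a,b)}(K)$ with circle action.

To each factor we attach a complex $C(M_i)$ with circle action. It has a basis whose elements $x$ carry \emph{slopes} $\mu(x)\in\RR$, and the elements of slope $<s$ span a subcomplex $C^{<s}(M_i)$ computing the limit of the Floer homologies of Hamiltonians of slope $<s$. For $s>0$ this limit is $FH^{[0,s)}_*(M_i)$. For a basis element $x=x_1\otimes\dots\otimes x_m$ of $\bigotimes C(M_i)$ put
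$$\Omega^a_x=\{w\in\Omega:\ \mu(x_1)w_1+\dots+\mu(x_m)w_m\ge a\}.$$
We write $\bar C^*$ for Alexander--Spanier cochains.

\medskip
\noindent{\bf Theorem A (K\"unneth formula).} {\it For any commutative ring of coefficients, any compact $\Omega\subset\RR^m_+$ and any $-\infty<a<b\le\infty$, there is a zigzag of $S^1$-equivariant quasi-isomorphisms
\begin{equation}\label{main}
FC^{[a,b)}(M_\Omega)\ \simeq\ \bigoplus_x\ x\otimes\bar C^{-*}(\Omega_x^a,\Omega_x^b).
\end{equation}
On the right the circle acts diagonally on $\bigotimes C(M_i)$. The differential is the sum of the coboundary and of the differential of $\bigotimes C(M_i)$ combined with restriction of cochains. The zigzag is natural in $a$ and $b$ and under passage to compact subsets of $\Omega$. For $b>0$ it takes $c_*(\alpha_1\times\dots\times\alpha_m)$ to $c_*\alpha_1\otimes\dots\otimes c_*\alpha_m\otimes1$.}
\medskip

The cochains disappear when $\Omega$ is convex. For instance, with $\mu_+=\max(\mu,0)$,
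\begin{align}
FC^{[0,b)}(M\times N)&\simeq\operatorname{span}\{x\otimes y:\ \mu_+(x)+\mu_+(y)<b\},\label{cart}\\
FC^{[0,b)}(M\times_2N)&\simeq C^{<b}(M)\otimes C^{<b}(N).\label{join}
\end{align}
Oancea's formula follows from \eqref{cart} by taking $b=\infty$ and forgetting the circle action.

Several refinements of \cite{Oa} are known. McLean \cite[Theorem 4.1]{Mc} treats the filtration up to rescaling, Groman \cite{Gr} treats geometrically bounded manifolds, and Bro\'ci\'c and Cant \cite{BC} construct a filtered K\"unneth map for the product with a disc. In view of these works and of \cite{FHW}, we do not claim the non-equivariant form of \eqref{cart} as new. The closest work is that of Li and Zhang \cite{LZ} on the Chiu--Tamarkin complex, a sheaf theoretic invariant of open subsets of cotangent bundles. They prove a filtered equivariant K\"unneth formula for Cartesian products. They also give a chain model for toric domains which recovers the one conjectured by Irie \cite{Ir} and which is the counterpart of \eqref{main} for discs. Their complex computes Floer homology non-equivariantly \cite{KSZ}. The equivariant comparison is a conjecture in \cite{LZ}, where it is noted that no proof of an equivariant K\"unneth formula in Floer homology seems to be available, even without filtration. Theorem A supplies one, for arbitrary factors and arbitrary $\Omega$.

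Our applications concern capacities. Over a field, Viterbo's capacity $c(M)$ is the infimum of those $b$ for which $c_*[M]$ vanishes in $FH^{[0,b)}_*(M)$. The inequality $c(M\times N)\le2\min(c(M),c(N))$ is due to Biolley and Oancea \cite{Oa} and was later strengthened by Biolley. Exact values are known for Cartesian products of domains in cotangent bundles \cite{LZ} and for $p$-products of convex bodies \cite{HO}.

\medskip
\noindent{\bf Theorem B.} {\it Let $\Omega=\{f\le1\}$, where $f:\RR^m_+\to\RR_+$ is continuous, homogeneous of degree one, positive away from $0$ and nondecreasing in each variable. For connected Liouville domains $M_i$ we have, with $\infty\cdot0=0$,
$$c(M_\Omega)=\min_{f(w)=1}\ \sum_i c(M_i)\,w_i .$$
In particular $c(M\times N)=\min(c(M),c(N))$.}
\medskip

Let $c_k$ be the Gutt--Hutchings capacities \cite{GH}, with $c_0=0$. For $p\in[1,\infty]$, $p\ne2$, put $q=p/(p-2)$ and $\|(s,t)\|_q=(s^q+t^q)^{1/q}$, with $q=1$ if $p=\infty$.

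\medskip
\noindent{\bf Theorem C.} {\it Let $X,Y$ be connected Liouville domains with vanishing first Chern class, for instance star-shaped domains.
\begin{enumerate}
\item[(a)] The sequence $c_k(X\times_2Y)$, $k\ge1$, is obtained by listing all the $c_i(X)$ and $c_j(Y)$, $i,j\ge1$, in nondecreasing order with repetitions.
\item[(b)] We have
\begin{align*}
c_k(X\times_pY)&\le\min_{i+j=k,\ i,j\ge0}\|(c_i(X),c_j(Y))\|_q&&\text{if }2<p\le\infty,\\
c_k(X\times_pY)&\ge\max_{i+j=k+1,\ i,j\ge1}\|(c_i(X),c_j(Y))\|_q&&\text{if }1\le p<2.
\end{align*}
\item[(c)] For every $p\neq2$ the inequality is strict for some convex toric domains $X\subset\CC^4$, $Y\subset\CC^2$, which can be taken arbitrarily $C^\infty$-close to balls. One can take $k=5$ if $p>2$ and $k=2$ if $p<2$.
\end{enumerate}}
\medskip

Here convex means convex as a subset of $\CC^n$. Haim-Kislev and Ostrover \cite[Conjecture 1.6]{HO} conjectured (a), and equality in (b). They state this for the Ekeland--Hofer capacities and, in a remark, for the $c_k$; we only treat the latter. The case $p=\infty$ is the product formula of Floer and Chekanov, see \cite{CHLS,GH,LZ}. For their sheaf theoretic capacities, Li and Zhang prove (b) when $p=\infty$ and give counterexamples to equality for large $p$. They predict that the conjecture holds for $p=2$ and fails for all other $p$. Cant \cite{Ca} proves a special case of the product formula for the $c_k$. Products of convex domains are also the subject of the preprint \cite{Ch}, which we have not been able to consult and which may overlap with Theorem C in the convex case.

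Section \ref{defs} defines the complexes. Theorem A is proved in Section \ref{proofA}, and Theorems B and C in Section \ref{appli}.

The obstacle to proving Theorem A by the method of \cite{Oa} is that sums $H_1+\dots+H_m$ are cofinal only for sets which are products. The fibres of $r$ are products, and we pass from the fibres to $M_\Omega$ by the Mayer--Vietoris property discovered by Varolgunes \cite{Va} (see \cite{Ah} for an equivariant version). This requires a K\"unneth map which is strictly natural in the set, in the action level and in the circle action. We obtain one by putting all Floer data into a single complex, modelled on Hutchings' cubical construction of Floer homology for families \cite{Hu}. A compact set then only selects a filtration of this complex.

\section{Definition of the Floer complexes}\label{defs}

We use without further comment the standard transversality, compactness, gluing and orientation theory for Floer's equation with parameters on exact manifolds, see \cite{FHS,BO,Va}. Complexes are graded modulo $2$ and regarded as $2$-periodic $\ZZ$-graded complexes. They are $\ZZ$-graded when the first Chern classes vanish. Nothing changes if one keeps only contractible orbits and grades as in \cite{Oa}.

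Let $\lambda$ be the Liouville form, $\omega=d\lambda$, $\iota_{X_H}\omega=dH$ and $\cA_H(x)=-\int x^*\lambda-\int H\,dt$. Orbits are always $1$-periodic. A solution of $u_s+J(u_t-X_H)=0$ running from $x$ to $y$ satisfies
\begin{equation}\label{energy}
\cA(y)=\cA(x)-\int|u_s|^2-\int\partial_sH .
\end{equation}
Let $\cS_i\subset\RR$ consist of $0$ and of the periods of closed characteristics on $\partial M_i$, taken with both signs. It is closed and nowhere dense. The orbits of a Hamiltonian $f(r_i)$ lie on the levels where $f'\in\cS_i$ and have action $r_if'-f$.

\subsection*{Circle actions}
Let $\cU$ be the category of smooth singular simplices of $\CP^\infty=BS^1$. We view an object $U$ as a convex set carrying the pullback of the Hopf bundle and of its connection. A \emph{complex with circle action} is a functor from $\cU$ to chain complexes which sends every arrow to a quasi-isomorphism, in other words a local system of complexes on $BS^1$. Equivariant maps are natural transformations, the diagonal action is the objectwise tensor product, and equivariant homology is the homology of the homotopy colimit. All maps in the proof of Theorem A are natural in $U$. To see that they are quasi-isomorphisms we may therefore fix $U$.

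\subsection*{Cubes}
Fix on each $\{r_i>0\}$ a compatible almost complex structure which is invariant under the Liouville flow and of contact type, meaning $\lambda\circ J=dr_i$. A \emph{datum} on $\widehat M_i$ is a time-dependent pair $(H,J)$ such that, for large $r_i$, the structure $J$ is the fixed one and $H=\mu_ir_i+\text{const}$. The slope $\mu_i$ can be any real number. A datum on $V$ is a pair which, outside a compact set, is a direct sum of data on the factors.

Let $I=[0,1]$. Consider a smooth map $\beta:I^d\to U$ and a smooth family of data $(H_z,J_z)$, $z\in I^d$, whose time variable runs through the Hopf fibre over $\beta(z)$. The conditions at infinity are to hold uniformly in $z$. A \emph{trajectory} is a pair $(\gamma,u)$, taken modulo translation. Here $\gamma$ is a flow line of $\sum z_j(1-z_j)\partial_{z_j}$ and $u$ is a finite energy solution of Floer's equation for the data along $\gamma$, the fibres being identified by parallel transport.

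\begin{defi}
Such a family is a \emph{cube} if each slope $\mu_i(z)$ is nondecreasing in each $z_j$, if at every vertex $\mu_i\notin\cS_i$ and all orbits are nondegenerate, and if all trajectories are regular.
\end{defi}

Where $r_i$ is large the equation splits and the usual maximum principle applies to $r_i\circ u$. The trajectories of a cube therefore stay in a compact set.

Let $T$ be generated by the pairs $[\sigma,x]$, where $\sigma$ is a cube and $x$ is an orbit at its first vertex $\mathbf0$. The degree is $\dim\sigma+|x|$. We set $[\sigma,x]=0$ if $\sigma$ is \emph{degenerate}, that is, independent of one coordinate. Put
\begin{equation}\label{diff}
\partial[\sigma,x]=\sum_{v,y}n(x,y)\,[\sigma|_{[v,\mathbf1]},y]+\sum_j\pm[\sigma|_{z_j=0},x].
\end{equation}
Here $y$ is an orbit at a vertex $v$, the number $n(x,y)$ counts rigid trajectories from $x$ to $y$, and $[v,\mathbf 1]$ is the face between $v$ and the last vertex. The signs come from coherent orientations and from the orientation of the cube; if $V$ is a point, \eqref{diff} is the cubical boundary.

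We have $\partial^2=0$: terms with two trajectories are ends of one-dimensional moduli spaces, and the other terms cancel in pairs. Degenerate cubes do span a subcomplex. Indeed, if $\sigma$ is independent of $z_j$, then $\gamma_j$ can be translated by itself. So the only rigid trajectory on which $z_j$ varies is constant otherwise, and it cancels the face $z_j=0$. Ordering generators by dimension and then by action shows that $T$ is a union of \emph{finite} subcomplexes, spanned by finitely many generators, on which $\partial$ is strictly triangular.

\subsection*{Filtrations}
We do not ask cubes to be monotone. Instead we put
$$\kappa(\sigma)=\sup_\gamma\int\max\big(-\nabla_{\dot\gamma}H\big)\,ds ,$$
where $\gamma$ runs through the paths from $\mathbf0$ to $\mathbf1$ with nondecreasing coordinates, $\nabla$ is the derivative along horizontal lifts, and the maximum is over time and over $V$. This is finite because the slopes are nondecreasing. To $g=[\sigma,x]$ we attach the continuous function on $V$
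\begin{equation}\label{weight}
H_g=\cA(x)+\kappa(\sigma)+\max_tH_{\mathbf1}(t,\cdot).
\end{equation}
We have $\kappa(\sigma|_{[\mathbf0,v]})+\kappa(\sigma|_{[v,\mathbf1]})\le\kappa(\sigma)$ and $\max_tH_v\le\kappa(\sigma|_{[v,\mathbf1]})+\max_tH_{\mathbf1}$. By \eqref{energy} we also have $\cA(y)\le\cA(x)+\kappa(\sigma|_{[\mathbf0,v]})$ in \eqref{diff}. Hence $H_{g'}\le H_g$ whenever $g'$ occurs in $\partial g$.

For a lower semicontinuous $F:V\to\RR\cup\{\infty\}$, write $H\prec F$ if $F-H$ is positive and tends to $+\infty$ at infinity. Let $T^{<a}(F)$ be the subcomplex spanned by those $g$ with $H_g-a\prec F$. If $F$ is $0$ on a compact set $K$ and $\infty$ elsewhere, we write $T^{<a}(K)$. We put $T^{[a,b)}(K)=T^{<b}(K)/T^{<a}(K)$, where $T^{<\infty}(K)=T$.

\begin{lem}\label{cone}
Assume that $m=1$ or that $F=\infty$ outside a compact set. The inclusions of the $0$-cubes over a fixed point of $U$ induce an isomorphism
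$$\varinjlim_{H\prec F}FH^{<a}_*(H)\longrightarrow H_*(T^{<a}(F)).$$
\end{lem}

\begin{proof}
The map is well defined, since an increasing homotopy is a $1$-cube with $\kappa\le0$.

Let $X\subset T$ be a finite subcomplex. Let $L$ be an autonomous Hamiltonian whose slopes avoid the $\cS_i$ and are at least those occurring in $X$. Choose a nondegenerate $L'\ge L$ close to $L$ and with the same slopes. Choose a nondecreasing homotopy from $L$ to $L'$ such that none of the finitely many orbits of $L'$ is an orbit throughout the homotopy.

For each cube $\sigma$ of $X$, and each of its faces, we define a cube $\sigma^+$ with one more coordinate $y$, in three stages. First the Hamiltonian is $(1-\chi(y))H_z+\chi(y)L$, with $\chi$ increasing from $0$ to $1$. Next it stays equal to $L$, which makes sense over any fibre, while $\beta$ is contracted linearly to the fixed point. Finally it follows the homotopy to $L'$. The almost complex structures are chosen by induction on the dimension. We take them constant on $y=1$, and pulled back if $\sigma$ is degenerate. A trajectory on which $y$ varies has $\gamma$ injective and $u_s\not\equiv0$, so a generic choice is regular.

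Put $D[\sigma,x]=\pm[\sigma^+,x]$. The face $y=1$ is constant, so \eqref{diff} gives
$$\partial D+D\partial=R-\mathrm{id},$$
where $R:X\to FC(L')$ counts trajectories ending at the last vertex of $\sigma^+$.

To estimate $\kappa(\sigma^+)$, take a nondecreasing path $(z(s),y(s))$ and let $k(s)$ be the integral of $\max(-\nabla_{\dot z}H)$ up to time $s$. The last two stages contribute at most $0$. The first contributes at most
$$\int(1-\chi)\dot k+\dot\chi\max(H_{z}-L)=\int\dot\chi\,\big(k+\max(H_{z}-L)\big)\le\kappa(\sigma)+\max(H_{\mathbf1}-L).$$
For $g=[\sigma,x]$ and $d_g=\max(H_g-L)$ we obtain
\begin{equation}\label{conebound}
\cA(Rg)\le\cA(x)+\kappa(\sigma^+)\le d_g,\qquad H_{Dg}\le d_g+\max_tL'.
\end{equation}

Now let $X\subset T^{<a}(F)$. Under either assumption we can choose $L,L'\prec F$ with $L>H_g-a$ for all generators $g$ of $X$; for $m=1$ we give $L$ the largest slope occurring in $X$. Then $d_g<a$, so $R$ takes values in $FC^{<a}(L')$ and $D$ in $T^{<a}(F)$. This proves surjectivity. If a cycle $\xi\in FC^{<a}(H)$ equals $\partial\zeta$ in $T^{<a}(F)$, choose $X$ to contain $\xi$ and $\zeta$, and choose $L>H$. Then $R\xi$ is the image of $\xi$ under a monotone continuation map, and $R\xi=\partial R\zeta$. This proves injectivity.
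\end{proof}

In particular all these complexes are complexes with circle action. By the five lemma, $T^{[a,b)}(K)$ computes $\varinjlim FH^{[a,b)}_*(H)$ over the Hamiltonians negative on $K$.

We write $T_V$ for the complex of the given product decomposition of $V$. For a single Liouville domain $W$ the construction with $m=1$ gives a complex $T_W$. The complexes of the introduction are
$$FC^{[a,b)}(K)=T_W^{[a,b)}(K)\quad\text{where }\widehat W=V,\qquad C(M_i)=T_{M_i},$$
and $\mu([\sigma,x])$ is the slope at the last vertex of $\sigma$. Since $C^{<s}(M_i)=\bigcup_aT^{<a}_{M_i}(sr_i)$, Lemma \ref{cone} shows that it has the stated homology.

We shall need the integrated maximum principle of \cite[Lemma 7.2]{AS} in the following form.

\begin{lem}\label{escape}
Let $W\subset V$ be a Liouville subdomain with radial coordinate $\rho$. Suppose that near $\partial W$ the structure $J$ is of contact type and $H=\tau(s)\rho+c$ with $c$ constant, and that $\partial_sH\ge0$ outside $W$. Let $u$ be a solution from $x$ to $y\subset\operatorname{int}W$. If $x\subset\operatorname{int}W$, then $u$ stays in $W$. If $x$ is disjoint from $W$, then $\cA(x)\ge-c$.
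\end{lem}

\begin{proof}
Assume $c=0$, and let $\Sigma$ be the part of the cylinder mapped beyond a generic level just outside $\partial W$. By Stokes' theorem, $\int_\Sigma|u_s|^2$ is at most $\int_{\partial\Sigma}\lambda(du-X_H\,dt)$, plus $\cA(x)$ in the second case. The boundary integral is nonpositive because $\lambda\circ J=d\rho$. This proves the second claim. In the first case $u_s=0$ on $\Sigma$, which forces $\Sigma=\emptyset$.
\end{proof}

Finally, our circle action gives the usual equivariant theory. The argument is the comparison of cubical and Morse models in \cite{Hu}.

\begin{lem}\label{borel}
For $s\notin\cS_i$, the equivariant homology of $C^{<s}(M_i)$ is isomorphic, naturally in $s$, to the $S^1$-equivariant Floer homology of slope $s$ of \cite{BO,GH}.
\end{lem}

\begin{proof}
The latter is the limit over $N$ of the homologies of complexes $FC^N$. These are defined by a family of data of slope $s$ over $\CP^N$, with time running through the Hopf fibres, by counting solutions along the gradient lines of a perfect Morse function.

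To a generator $[\sigma,x]$ over $\CP^N$ assign the count of solutions along paths with three parts. The first is a half flow line in $I^d$ from $\mathbf0$ to an arbitrary point $z$. The second joins the datum at $z$, with nondecreasing slope, to that of the family at a point near $\beta(z)$; it is chosen generically, by induction on $d$. The third is the half gradient line from that point. The ends of the one-dimensional moduli spaces give \eqref{diff} and the differential of $FC^N$. We get a chain map from the homotopy colimit over $\CP^N$ to $FC^N$, compatible up to homotopy with increasing $N$ and $s$.

Filter both sides by open sublevel sets $O_0\subset\dots\subset O_N$, where $O_j$ contains $j+1$ critical points. The $j$-th graded piece of the source computes the homology of $(O_j,O_{j-1})$ with coefficients in our local system. Its classes are therefore of the form $[\sigma,\xi]$, where $\sigma$ parametrizes the unstable disc of the new critical point and $\xi$ is a Floer cycle. This disc meets the stable manifold once. On graded pieces our map is thus a continuation isomorphism.
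\end{proof}

\section{Proof of Theorem A}\label{proofA}

In part I we replace $T_W$ by $T_V$. Part II is the Mayer--Vietoris property. In part III we prove the formula over a point of $\RR^m_+$, and in part IV over any $\Omega$.

\medskip
\noindent{\bf I. Behaviour at infinity.} Let $\widehat W=V$, with radial coordinate $\rho$. Rescaling $W$ does not change $T_W$, so we may assume that its interior contains $M_\Omega$.

\begin{prop}\label{compare}
There is a zigzag of quasi-isomorphisms $T_V^{[a,b)}(K)\simeq T_W^{[a,b)}(K)$, natural in $U$, in $-\infty<a<b\le\infty$ and in the compact set $K\subset\operatorname{int}W$.
\end{prop}

\begin{proof}
Call a cube of $T_V$ \emph{collared} if it has the following properties.
\begin{itemize}
\item Near $\partial W$, the structure $J$ is the one fixed for $W$ and $H_z=\tau(z)\rho$. At the vertices $\tau$ is positive and is not a period of $\partial W$.
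\item Outside $W$ we have $\nabla_{z_j}H\ge0$ for all $j$.
\item At the vertices, the orbits outside $W$ have negative action.
\end{itemize}
These cubes span a subcomplex $T'\subset T_V$. Restricting a collared cube $\sigma$ to $W$ and extending linearly gives a family $\sigma_W$. By Lemma \ref{escape}, its trajectories are exactly those of $\sigma$ with both ends in $W$, and $\sigma$ has no trajectory from an outer orbit to an inner one. So $\sigma_W$ is a cube, and we get a chain map $\pi:T'\to T_W$ sending $[\sigma,x]$ to $[\sigma_W,x]$ if $x\subset W$ and to $0$ otherwise. Since $\kappa(\sigma_W)\le\kappa(\sigma)$, we have $H_{\pi g}\le H_g$ on $W$. The zigzag is $T_V\leftarrow T'\to T_W$.

We construct cofinal collared Hamiltonians by a variant of the cutoff in \cite{He,Oa}. Suppose that finitely many functions are given which are negative on $K$ and bounded by $E\sum r_i$ outside $W$, with $E>0$. Fix $B$ with $\{\rho\le2\}\subset\bigcap_i\{r_i\le B\}$. Fix a convex function $\theta$ which vanishes on $[0,B]$ and has slope $1$ on $[B+1,\infty)$. Choose $\nu>E$ outside all $\cS_i$. Then choose a large $\tau>m\nu(B+1)$ at distance $\eta>0$ from the set consisting of $0$ and the periods of $\partial W$. For $A>1$ let $\ell(\rho)$ be equal to $\tau\rho$ for $\rho\le A$, concave and nondecreasing, and constant for $\rho\ge A+1$. Near $\partial W$ and outside $W$ put
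$$L=\ell(\rho)+\nu A\sum_i\theta(r_i/A).$$
This is split outside a compact set. We have $L\ge\tau\rho/2>E\sum r_i$ for $1\le\rho\le A+1$, and $L\ge\tau A+\nu\sum(r_i-A(B+1))>E\sum r_i$ for $\rho\ge A+1$. Extend $L$ over $W$ so that it exceeds the given functions and is negative on $K$.

The orbits in $\{A\le\rho\le A+1\}$ have action at most $(\tau-\eta)(A+1)-\tau A$. The remaining outer orbits have action at most $m\nu A(B+1)-\tau A$. Both bounds tend to $-\infty$ with $A$.

In the proof of Lemma \ref{cone} take such an $L$, larger outside $W$ than all the $H_z$, and make all perturbations away from $\partial W$. Then $\sigma^+$ is collared if $\sigma$ is. So Lemma \ref{cone} holds for $T'$, and by cofinality $T'\to T_V$ is a quasi-isomorphism in each window. The Hamiltonians $L'_W$ are cofinal for $T_W$. For large $A$ the outer orbits have action $<a$, so that $\pi:FC^{[a,b)}(L')\to FC^{[a,b)}(L'_W)$ is an isomorphism. Hence $\pi$ is a quasi-isomorphism in each window as well.
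\end{proof}

\medskip
\noindent{\bf II. The Mayer--Vietoris property.} We adapt the argument of \cite{Va}. Let $\Omega_1,\Omega_2\subset\RR_+^m$ be compact. Put
$$\Omega_{00}=\Omega_1\cup\Omega_2,\quad\Omega_{10}=\Omega_1,\quad\Omega_{01}=\Omega_2,\quad\Omega_{11}=\Omega_1\cap\Omega_2,$$
and $K_v=r^{-1}(\Omega_v)$ for $v\in\{0,1\}^2$.

\begin{prop}\label{MV}
The square of inclusions formed by the complexes $T_V^{<a}(K_v)$ has acyclic total complex.
\end{prop}

\begin{proof}
a. We first construct cofinal quadruples of Hamiltonians. We use smooth functions on $\RR^m_+$ which are independent of $w_i$ for small $w_i$. Their pullbacks by $r$ are smooth, and their flows preserve $r$.

Let $G_v$ be Hamiltonians negative on $K_v$. Choose $\delta>0$ and open sets $N_v\supset\Omega_v$ such that $G_v<-\delta$ over $N_v$ and $N_{11}\subset N_{10}\cap N_{01}$. Choose $\varphi,\psi\ge0$ with disjoint compact supports, such that $\varphi$ vanishes near $\Omega_1$ and is very large on $\Omega_2\setminus N_{11}$, while $\psi$ vanishes near $\Omega_2$ and is very large on $\Omega_1\setminus N_{11}$. Then $-\delta+v_1\varphi+v_2\psi>G_v$ over a neighbourhood of $\Omega_{00}$. Choose $f\ge-\delta$ equal to $-\delta$ on $\Omega_{00}$, very large outside that neighbourhood, and split at infinity with large slopes outside the $\cS_i$. Then $f+v_1\varphi+v_2\psi$ exceeds $G_v$ and is negative on $K_v$.

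Let $G$ be a small compactly supported perturbation of $f$ such that the four Hamiltonians $G+v_1\varphi+v_2\psi$ are nondegenerate and have no orbit of action $a$. Along their orbits $r$ is almost constant. Hence \emph{each orbit misses the support of $\varphi$ or that of $\psi$}.

b. Fix $J$ regular for all four. For small $\eta>0$ the family $G+z_1(\varphi+\eta)+z_2(\psi+\eta)$ is strictly increasing in both variables. A much smaller perturbation, trivial at the vertices, makes it an increasing $2$-cube $\sigma$ with constant $\beta$. Let $Z(\sigma)=\bigoplus_vFC^{<a}(H_v)$, with the differential counting all rigid trajectories of $\sigma$. We claim that $Z(\sigma)$ is acyclic.

Filter it by the values which the actions take at $\eta=0$. As $\eta$ and the perturbation tend to $0$, trajectories preserving this filtration converge to broken trajectories of the family $G+z_1\varphi+z_2\psi$. By \eqref{energy} these have $u_s\equiv0$. For small $\eta$ each graded piece is therefore a direct sum indexed by loops $x$.

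Suppose that $x$ misses the support of $\varphi$; the other case is symmetric. Then $x$ occurs in a graded piece at $(0,v_2)$ if and only if it occurs at $(1,v_2)$. Between these two generators the unperturbed family has only the constant solution. It is regular, since the equation is translation invariant near $x$. So the corresponding coefficient is $\pm1$. The summand of $x$ is thus the cone of an isomorphism, and the claim follows.

c. Choose a sequence $\sigma_1,\sigma_2,\dots$ of such squares whose vertices $H_v^\nu$ are cofinal for $K_v$, and such that $\sigma_{\nu+1}$ is strictly larger than $\sigma_\nu$ at each point of $I^2$. Join consecutive squares by increasing $3$-cubes, obtained by perturbing the linear interpolation. Let $X_v^\nu$ be freely generated by the pairs $[\tau,x]$ with $\cA(x)<a$, where $\tau$ is a face of the first $\nu-1$ of these $3$-cubes all of whose vertices have labels $\le v$. It is a complex under \eqref{diff} and maps to $T_V^{<a}(K_v)$. Let $Y_v^\nu\subset X_v^\nu$ be spanned by the faces of $\sigma_\nu$.

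Filter $X_v^\nu$ by the first vertex of $\tau$. The graded piece of a vertex is its Floer complex, tensored with one acyclic two-term complex for each edge leaving it. Only the last vertex has no such edge. The same holds for $Y^\nu_v$. Hence the inclusions $FC^{<a}(H_v^\nu)\subset Y_v^\nu\subset X_v^\nu$ are quasi-isomorphisms, and by Lemma \ref{cone} so is $\bigcup_\nu X_v^\nu\to T_V^{<a}(K_v)$. The total complex of the square $Y^\nu$ is quasi-isomorphic to $Y^\nu_{11}/(Y^\nu_{10}+Y^\nu_{01})=Z(\sigma_\nu)$, which is acyclic. We conclude by passing to the limit.
\end{proof}

\medskip
\noindent{\bf III. The fibres of $r$.} A \emph{weighted complex} is a complex with a basis and with upper semicontinuous functions $h_g:\RR^m_+\to\RR$ such that $h_{g'}\le h_g$ whenever $g'$ occurs in $\partial g$. A \emph{pointwise equivalence} is a chain map which does not increase weights and which, for all $w$ and $a$, is a quasi-isomorphism between the subcomplexes spanned by $\{g:h_g(w)<a\}$.

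We give $T_V$ and $T_{M_i}$ the weights $h_g(w)=\max_{r=w}H_g$. On a tensor product, $g_1\otimes\dots\otimes g_m$ has weight $\sum h_{g_i}(w_i)$.

\begin{prop}\label{fibres}
There is a zigzag of pointwise equivalences, natural in $U$, between $T_V$ and the complex $\bigotimes C(M_i)$ with the linear weights $\sum\mu(x_i)w_i$.
\end{prop}

\begin{proof}
a. A \emph{split cube} is a tuple of families $\sigma_i$ on the $\widehat M_i$, parametrized by the same $I^d$, each with its own map $\beta_i:I^d\to U$. Its trajectories are tuples $(\gamma,u_1,\dots,u_m)$, and we impose the same conditions as for cubes. Split cubes generate a complex $T^{\rm sp}$. We define $H_g$ as the sum of the expressions \eqref{weight} for the $\sigma_i$. Let $T^{\rm diag}$ be the subcomplex where $\beta_1=\dots=\beta_m$. We have maps
\begin{equation}\label{cross}
\textstyle\bigotimes T_{M_i}\longrightarrow T^{\rm sp}\longleftarrow T^{\rm diag}\longrightarrow T_V .
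\end{equation}
The last one is the direct sum of data. The first is the Cartesian product of cubes. Before division by translations, the moduli spaces of a product are the products of those of the factors. They are therefore regular, and a rigid trajectory is constant in all factors but one. So the first map is a chain map. None of the maps increases weights.

Fix $w$ and put $K_i=r_i^{-1}(w_i)$. We claim that in each of the four complexes the $0$-cubes identify the homology of the part of weight $<a$ at $w$ with
$$\varinjlim FH_*^{<a}(H_1+\dots+H_m),\qquad H_i<0\text{ on }K_i .$$
For $T_V$ this is Lemma \ref{cone}, because these sums are cofinal among the Hamiltonians negative on $\prod K_i$.

In the other cases take a finite subcomplex whose weights at $w$ are $<a-m\varepsilon$. Choose $L_i$ negative on $K_i$ and such that $L_i>G-\max_{K_i}G-\varepsilon$ for each of the finitely many summands $G$ on $\widehat M_i$ of the functions $H_g$. Then $\max(H_g-\sum L_i)<a$. For $T^{\rm sp}$ and $T^{\rm diag}$ we form $\sigma^+$ in all factors at once, and the proof of Lemma \ref{cone} applies unchanged. For $\bigotimes T_{M_i}$ we use $R_1\otimes\dots\otimes R_m$ and the homotopy $\sum_iR_1\otimes\dots\otimes R_{i-1}\otimes D_i\otimes\mathrm{id}$. By \eqref{conebound} these take values in action, respectively weight, less than $a$, and we conclude in the same way. Thus \eqref{cross} consists of pointwise equivalences.

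b. We now make the weights of a single factor linear, and drop the index $i$. Put
$$h'_g(w)=w\sup_{w'\ge w}\frac{h_g(w')}{w'}\quad(w>0),\qquad h'_g(0)=\max(h_g(0),0).$$
This is upper semicontinuous, and it dominates both $h_g(w)$ and $\mu(g)w$. We claim that the identity maps
\begin{equation}\label{linear}
(T_M,h)\longleftarrow(T_M,h')\longrightarrow(T_M,\mu w)
\end{equation}
are pointwise equivalences.

Let $w=0$ and let $K$ be the skeleton. We must show that $T^{<a}(K)$ is acyclic for $a\le0$, and that its inclusion in $T_M$ is a quasi-isomorphism for $a>0$. Take convex functions $f(r)$ equal to $-\varepsilon$ near $0$ and of slope $\mu$ for $r\ge\delta$. They are cofinal as $\mu\to\infty$ and $\varepsilon,\mu\delta\to0$. Their actions lie in $[\varepsilon,\varepsilon+\mu\delta]$, so Lemma \ref{cone} gives both claims.

Let $w>0$ and $s=a/w$. Let $F_1$ equal $sr$ on $\{r\ge w\}$, let $F_2$ equal $a$ on $\{r=w\}$, and let both be $\infty$ elsewhere. The parts of weight $<a$ in \eqref{linear} are $T^{<0}(F_2)$, $T^{<0}(F_1)$ and $\bigcup_cT^{<c}(F_1)$. By Lemma \ref{cone} we must show that the maps
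\begin{equation}\label{limits}
\varinjlim_{H\prec F_2}FH_*^{<0}(H)\longleftarrow\varinjlim_{H\prec F_1}FH_*^{<0}(H)\longrightarrow\varinjlim_{H\prec F_1}FH_*(H)
\end{equation}
are isomorphisms. Choose $\mu<s$ at distance $\eta>0$ from $\cS$, and $0<\varepsilon<w\min(\eta,s-\mu)$. Let $f$ be constant near $0$ and equal to $\mu r+\varepsilon$ near $[w,\infty)$, with $(f/r)'<0$. Such functions can be arbitrarily large on compact subsets of $[0,w)$, so they are cofinal for $F_1$. All their orbits lie in $\{r<w\}$ and have action $rf'-f<0$. Hence the right map in \eqref{limits} is an isomorphism.

Let $\psi(r)$ be convex, zero near $[0,w]$ and linear at infinity. The functions $f+\psi$ are cofinal for $F_2$. An orbit in $\{r>w\}$ has $\psi'\ge\eta$, so its action is
$$r\psi'-\psi-\varepsilon\ge w\psi'-\varepsilon>0 .$$
After small perturbations, the same in $\{r<w\}$ for both Hamiltonians, the complexes $FC^{<0}(f)$ and $FC^{<0}(f+\psi)$ have the same generators. By Lemma \ref{escape} the continuation map is the identity. Hence the left map in \eqref{limits} is an isomorphism too.

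c. We apply \eqref{linear} to one factor of $\bigotimes T_{M_i}$ at a time. To see that this gives pointwise equivalences, exhaust the other factors by finite triangular subcomplexes and filter these one generator at a time. On graded pieces we obtain the maps \eqref{linear}, with shifted values of $a$.
\end{proof}

\medskip
\noindent{\bf IV. From the fibres to $M_\Omega$.} Call a contravariant functor $Z$ from compact subsets of $\RR^m_+$ to complexes \emph{local} if $Z(\emptyset)$ is acyclic, if the square associated with any $\Omega_1,\Omega_2$ has acyclic total complex, and if $\varinjlim H_*Z(\Omega_\nu)=H_*Z(\bigcap\Omega_\nu)$ for decreasing sequences. The next lemma is a standard fact of sheaf theory.

\begin{lem}\label{local}
A morphism of local functors which is a quasi-isomorphism on points is a quasi-isomorphism on all compact sets.
\end{lem}

\begin{proof}
Its cone $Z$ is local and acyclic on points. We treat boxes by induction on their dimension. If a box is cut in halves along a fixed side, the halves meet in a box of lower dimension. So a nonzero class restricts nontrivially to one of them. Repeating this, we get a decreasing sequence of boxes on which the class survives. Their intersection has lower dimension, which is a contradiction. Finite unions of boxes follow by induction on the number of boxes. Every compact set is a decreasing intersection of such unions.
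\end{proof}

For a weighted complex $P$ put
$$\Gamma^a(\Omega;P)=\bigoplus_g\ g\otimes\bar C^{-*}(\Omega\cap\{h_g\ge a\}).$$
The filtration by the degree of $g$ is exhaustive, and bounded below in each total degree. It gives a convergent spectral sequence starting with
\begin{equation}\label{ss}
\textstyle\bigoplus_g\ g\otimes\bar H^{-*}(\Omega\cap\{h_g\ge a\}).
\end{equation}
Alexander--Spanier cohomology of compact sets has the Mayer--Vietoris and continuity properties \cite[Chapter 6]{Sp}. Hence $\Gamma^a(\cdot\,;P)$ is local. Its value on a point $w$ is the quotient of $P$ by the part of weight $<a$ at $w$. By Lemma \ref{local}, pointwise equivalences induce quasi-isomorphisms on $\Gamma^a(\Omega;\cdot)$.

The functor $\Omega\mapsto T_V^{[a,\infty)}(M_\Omega)$ is local too. Indeed, it has as a basis the generators $g$ for which $\Omega\cap\{h_g\ge a\}$ is nonempty. This gives the first and the last property, and the second is Proposition \ref{MV}. The map
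$$T_V^{[a,\infty)}(M_\Omega)\longrightarrow\Gamma^a(\Omega;T_V),\qquad g\longmapsto g\otimes1,$$
is an isomorphism on points, hence a quasi-isomorphism for all $\Omega$. Together with Propositions \ref{compare} and \ref{fibres} this proves \eqref{main} for $b=\infty$. For finite $b$ we take in each term the kernel of the surjection from level $a$ to level $b$. All maps used are natural in $U$, $a$, $b$ and $\Omega$.

It remains to follow $c_*$. This map is induced by any sufficiently small Morse function with small positive slopes, whose Floer complex is its Morse complex; continuation maps between such functions induce the usual identifications. In Proposition \ref{compare} we take a collared function without critical points outside $W$, so that $\pi$ is the identity on its Morse complex. In Proposition \ref{fibres} we take a sum of such functions on the factors. Its generators have weight $<b$ on $\Omega$ for all the weights considered, and on them \eqref{cross} and \eqref{linear} give the K\"unneth isomorphism of Morse complexes. This completes the proof of Theorem A. \hfill$\square$

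\section{Applications}\label{appli}

\subsection{Computation of Floer complexes}

\begin{prop}\label{convex}
If $\Omega$ is convex, then $FC^{[a,b)}(M_\Omega)$ is equivariantly quasi-isomorphic to the subquotient of $\bigotimes C(M_i)$ spanned by those $x$ for which
$$a\le\max_{w\in\Omega}\sum_i\mu(x_i)w_i<b .$$
\end{prop}

\begin{proof}
Each set $\Omega^a_x$ is convex or empty. By \eqref{ss}, the map $x\mapsto x\otimes1$ from this subquotient to the right side of \eqref{main} is a quasi-isomorphism.
\end{proof}

The unit square gives \eqref{cart}. For $v\in(0,\infty)^m$ and $b>0$, a simplex gives
\begin{equation}\label{simplex}
FC^{[0,b)}\big(\{\textstyle\sum v_ir_i\le b\}\big)\simeq\bigotimes C^{<v_i}(M_i).
\end{equation}
This contains \eqref{join}, as well as the identification $FC^{[0,s)}(M)\simeq C^{<s}(M)$.

\subsection{Viterbo's capacity}

The capacities of a set $M_\Omega$ which is not smooth are defined by the same formulas as in the smooth case. By monotonicity and scaling, they are the limits of the capacities of smooth approximations for all the sets in Theorems B and C.

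\begin{proof}[Proof of Theorem B]
Let $0<v_i<c(M_i)$ and $b=\min_{f=1}\langle v,w\rangle$. Then $\Omega$ contains the simplex $\{\langle v,w\rangle\le b\}$. Under \eqref{simplex} the fundamental class becomes a tensor product of nonzero classes. Hence $c(M_\Omega)\ge b$. Letting $v_i$ increase to $c(M_i)$ gives one inequality.

For the other, let $f(w^*)>1$ and $\sum c(M_i)w_i^*<b$. Since $f$ is monotone, the sets $O_i=\{w_i<w_i^*\}$ cover $\Omega$. Choose compact sets $\Omega_i\subset\Omega\cap O_i$ whose interiors in $\Omega$ cover $\Omega$. Let $\chi_i\in\bar C^0(\Omega)$ be their characteristic functions. Choose cycles $e_i\in C^{<\varepsilon}(M_i)$ representing the fundamental classes. If $w_i^*>0$, choose $y_i\in C^{<c(M_i)+\varepsilon}(M_i)$ with $\partial y_i=e_i$. If $w_i^*=0$, then $\chi_i=0$ and we take $y_i=0$. In $C(M_i)\otimes\bar C^{-*}(\Omega)$, with total differential $d$, put
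$$\xi_i=y_i\otimes\chi_i,\qquad\zeta_i=e_i\otimes1-d\xi_i=e_i\otimes(1-\chi_i)\pm y_i\otimes\delta\chi_i .$$
The cycle $\zeta_i$ is locally zero on the interior of $\Omega_i$. Multiplying by tensor and cup product, we get $\zeta_1\cdots\zeta_m=0$. Therefore
$$e_1\cdots e_m=d\sum_i\pm\,\zeta_1\cdots\zeta_{i-1}\,\xi_i\,e_{i+1}\cdots e_m .$$
In this primitive, a term containing the $y_i$ for $i\in S$ has a cochain supported in $\bigcap_{i\in S}O_i$. There its weight is at most $\sum c(M_i)w_i^*+\varepsilon\sum w_i$, which is $<b$ for small $\varepsilon$. So the coefficient of each $x$ vanishes on $\Omega^b_x$. By Theorem A the fundamental class is zero in $FH_*^{[0,b)}(M_\Omega)$. We conclude by letting $w^*$ decrease radially to a minimizer.
\end{proof}

\subsection{The Gutt--Hutchings capacities}

We now use rational coefficients and integer gradings. Let $W$ be connected of dimension $2n$. For small $s>0$ the homology of $C^{<s}(W)$ is $\QQ$ in degree $n$ and zero above. So the fundamental class lifts uniquely to an equivariant morphism $e:\QQ[n]\to C^{<s}(W)$, with the trivial action on the source.

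Call a complex $P$ with circle action and such a morphism \emph{pointed}. Let $N(P)$ be the supremum of $0$ and of those $k$ for which $e\otimes[\CP^{k-1}]$ vanishes in the equivariant homology of $P$. A pointed map $P\to P'$ implies $N(P)\le N(P')$. By Lemma \ref{borel} and the exact sequence relating full and positive equivariant homology, the definition in \cite[Section 4]{GH} reads
$$c_k(W)=\inf\{s:\ N(FC^{[0,s)}(W))\ge k\}.$$
The equivalence \eqref{simplex} is pointed, by the last assertion of Theorem A.

If $P$ has finite dimensional homology, it is described by a finite dimensional mixed complex $(P,\partial,\Delta)$, and the diagonal action is given by $\Delta\otimes1+1\otimes\Delta$. Put $P^h=(P[u],\partial+u\Delta)$, with $u$ of degree $-2$. Equivariant homology is the homology of $P^h[u^{-1}]/uP^h$, and $e\otimes[\CP^{k-1}]$ corresponds to $u^{1-k}e$. Let $\Lambda(P)$ be $H_*(P^h)$ modulo torsion, a free $\QQ[u]$-module. The long exact sequence of the quotient gives
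$$N(P)=\sup\{k:\ e\in u^k\Lambda(P)\}.$$
We have $(P\otimes P')^h=P^h\otimes_{\QQ[u]}P'^h$, hence $\Lambda(P\otimes P')=\Lambda(P)\otimes_{\QQ[u]}\Lambda(P')$. Reducing modulo $u$ we obtain
\begin{equation}\label{add}
N(P\otimes P')=N(P)+N(P').
\end{equation}
This is the algebra behind the additivity of the Fadell--Rabinowitz index under joins.

\begin{proof}[Proof of Theorem C, parts (a) and (b)]
If $s,t>0$ are not periods, then $C^{<s}(X)$ and $C^{<t}(Y)$ have finite dimensional homology. By \eqref{simplex} and \eqref{add},
\begin{equation}\label{count}
N\big(FC^{[0,a)}(\{sr_X+tr_Y\le a\})\big)=N(C^{<s}(X))+N(C^{<t}(Y)).
\end{equation}
For $s=t=a$ this says that the counting functions of the capacities add, on a dense set of values. This is (a).

Let $r_Z$ be the radial coordinate of $Z=X\times_pY$. H\"older's inequality and its reverse give
\begin{equation}\label{holder}
sr_X+tr_Y\le\|(s,t)\|_q\,r_Z\ \ (p>2),\qquad sr_X+tr_Y\ge\|(s,t)\|_q\,r_Z\ \ (p<2).
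\end{equation}
Take $a=\|(s,t)\|_q$. For $p>2$ the set in \eqref{count} contains $Z$. So $s>c_i(X)$ and $t>c_j(Y)$ imply $c_{i+j}(Z)\le a$. For $p<2$ it is contained in $Z$. So $s<c_i(X)$ and $t<c_j(Y)$ imply $c_{i+j-1}(Z)\ge a$.
\end{proof}

\noindent{\bf Remark.} Since $X\times_2Y\subset X\times Y$, parts (a) and (b) give $c_k(X\times Y)=c_k(X)$ whenever $c_1(Y)\ge c_k(X)$. In particular the $c_k$ are unchanged by taking the product with a large disc. The sheaf theoretic analogue is in \cite{LZ}.

\medskip
For part (c) we cut a toric domain into two pieces, as Li and Zhang do in their example. On $\CC^6$ put $w_i=\pi|z_i|^2$, $\xi=w_1$ and $\eta=w_2+w_3+w_4$. Given vectors $v,v',v''\in\ZZ^6_{\ge0}$, let $\ell$ be the function equal to $\langle v,w\rangle$ where $\xi>\eta$, to $\langle v',w\rangle$ where $\xi<\eta$, and to $\langle v'',w\rangle$ where $\xi=\eta$. Write $|v|=\sum v_i$. Maxima and minima of vectors are taken entrywise.

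\begin{lem}\label{two}
Let $Z\subset\CC^6$ be a star-shaped toric domain and $a>0$.
\begin{enumerate}
\item[(i)] If $|v|=|v'|=k$, $v''=\max(v,v')$ and $\ell\le ar_Z$, then $c_k(Z)\le a$.
\item[(ii)] If $v,v'$ have positive entries, $|v|=|v'|=k+5$, $v''=\min(v,v')$ and $\ell\ge ar_Z$, then $c_k(Z)\ge a$.
\end{enumerate}
\end{lem}

\begin{proof}
In case (i) increase $a$ slightly and add a small $\delta>0$ to all entries. In case (ii) decrease $a$ slightly and subtract $\delta$. The inequality on $\ell$ persists. Regard $V=\CC^6$ as a product of six completed discs. Put $P(K)=T_V^{[0,a)}(K)$ and $E_v=\{\langle v,w\rangle\le a\}$. All complexes below are pointed compatibly, by restriction from a large ball.

By \eqref{simplex}, the homology of $P(E_v)$ is one-dimensional, so $H_*(P(E_v)^h)$ is free of rank one. By \eqref{add} it equals $u^{-N_v}\QQ[u]\,e$, where $N_v=\sum\lfloor v_i\rfloor$. Restriction maps preserve $e$, so they are the obvious inclusions of these modules.

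(i) Here $N_v=N_{v'}=k$. Let $Z_1=Z\cap\{\xi\ge\eta\}$ and $Z_2=Z\cap\{\xi\le\eta\}$. Then $Z_1\subset E_v$, $Z_2\subset E_{v'}$ and $Z_1\cap Z_2\subset E_{v''}\subset E_v\cap E_{v'}$. By Proposition \ref{MV}, $P(Z)$ is the homotopy pullback of $P(Z_1)\to P(Z_1\cap Z_2)\leftarrow P(Z_2)$. It therefore receives a pointed map from the homotopy pullback $\Pi$ of $P(E_v)\to P(E_{v''})\leftarrow P(E_{v'})$. In degrees of the parity of $e$, the module $H_*(\Pi^h)$ is the intersection of the two submodules, namely $u^{-k}\QQ[u]\,e$. Hence $N(P(Z))\ge k$.

(ii) Here $N_v=N_{v'}=k-1$. Let
$$Z_1=E_v\cup(E_{v''}\cap\{\xi\le\eta\}),\qquad Z_2=E_{v'}\cup(E_{v''}\cap\{\xi\ge\eta\}).$$
Then $Z_1\cup Z_2=E_{v''}$ and $Z_1\cap Z_2=\{\ell\le a\}\subset Z$. By Proposition \ref{MV}, $P(Z_1\cap Z_2)$ is the homotopy pushout of $P(Z_1)\leftarrow P(E_{v''})\to P(Z_2)$. So $P(Z)$ maps to the homotopy pushout $\Pi$ of $P(E_v)\leftarrow P(E_{v''})\to P(E_{v'})$. The maps of modules are injective, so $H_*(\Pi^h)$ is their pushout. Modulo torsion this is $u^{1-k}\QQ[u]\,e$. Hence $N(P(Z))\le k-1$.
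\end{proof}

\begin{proof}[Proof of Theorem C, part (c)]
Let $g(\theta)=(1+\theta)(1-2\theta)^2$ on $[0,1]$. We have $0\le g\le2$, $g(0)=1$, $g(\frac12)=0$, $g(1)=2$, and $g\le1$ on $[0,\frac12]$. Define $X_\pm\subset\CC^4$ and the ellipsoid $Y=E(b,b+\varepsilon)\subset\CC^2$ by their radial coordinates
$$r_\pm=\frac{\xi+\eta}{1\pm\varepsilon g\big(\xi/(\xi+\eta)\big)},\qquad r_Y=\frac{w_5}{b}+\frac{w_6}{b+\varepsilon}.$$
These domains converge smoothly to balls as $\varepsilon\to0$, so they are convex for small $\varepsilon>0$. Moreover
\begin{align*}
X_+&\supset E(1,1,1,1)\cup E(\tfrac34,1+\varepsilon,1+\varepsilon,1+\varepsilon)\cup E(1+2\varepsilon,\tfrac34,\tfrac34,\tfrac34),\\
X_-&\subset E(2,1-\varepsilon,1-\varepsilon,1-\varepsilon)\cap E(1-2\varepsilon,2,2,2).
\end{align*}
For the ball this is clear. For the other four ellipsoids, note that on the segment $\xi+\eta=1$ the function $r_\pm$ has slope $O(\varepsilon)$. The radial coordinate of the ellipsoid is affine there, agrees with $r_\pm$ at one endpoint, and has a slope of the appropriate sign bounded away from $0$. Now $c_k$ of an ellipsoid is the $k$-th smallest positive multiple of its parameters \cite{GH}. Hence
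\begin{gather*}
c_1(X_+)\ge1,\quad c_3(X_+)\ge1+\varepsilon,\quad c_4(X_+)\ge1+2\varepsilon,\quad c_5(X_+)\ge2,\\
c_1(X_-)\le1-2\varepsilon,\quad c_2(X_-)\le1-\varepsilon .
\end{gather*}

\emph{The case $p>2$.} Take $X=X_+$, $b=\frac34$, $v=(0,1,1,1,1,1)$, $v'=(1,1,1,1,1,0)$ and $v''=\max(v,v')$. Then
$$\ell\le r_++(b+\varepsilon)r_Y\ \text{ on }\{\xi\ge\eta\},\qquad\ell\le(1+\varepsilon)r_++b\,r_Y\ \text{ on }\{\xi<\eta\}.$$
Since $t^q$ is convex, $\|(1,b+\varepsilon)\|_q\le\|(1+\varepsilon,b)\|_q$. By \eqref{holder} and Lemma \ref{two}(i),
$$c_5(X\times_pY)\le\|(1+\varepsilon,b)\|_q\le\tfrac74+\varepsilon .$$
On the other hand, for $i=5,4,3,2,1,0$ the number $\|(c_i(X),c_{5-i}(Y))\|_q$ is at least
$$2,\quad\|(1+2\varepsilon,b)\|_q,\quad\|(1+\varepsilon,b+\varepsilon)\|_q,\quad\|(1,\tfrac32)\|_q,\quad\|(1,\tfrac32)\|_q,\quad\tfrac94$$
respectively. Each of these is strictly larger than $\|(1+\varepsilon,b)\|_q$.

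\emph{The case $p<2$.} Take $X=X_-$, $b=1$, $v=(2,1,1,1,1,1)$, $v'=(1,1,1,1,2,1)$ and $v''=\min(v,v')$. Then
$$\ell\ge r_-+r_Y\ \text{ on }\{\xi\ge\eta\},\qquad\ell\ge(1-\varepsilon)r_-+(1+\varepsilon)r_Y\ \text{ on }\{\xi<\eta\}.$$
Since $t^q$ is convex and $q<0$, we have $\|(1,1)\|_q\ge\|(1-\varepsilon,1+\varepsilon)\|_q$. By \eqref{holder} and Lemma \ref{two}(ii),
$$c_2(X\times_pY)\ge\|(1-\varepsilon,1+\varepsilon)\|_q .$$
The two terms of the maximum in (b) are at most $\|(1-2\varepsilon,1+\varepsilon)\|_q$ and $\|(1-\varepsilon,1)\|_q$. Both are strictly smaller.
\end{proof}

\end{document}
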